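\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\aaf}{\mathfrak a}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\FF}{\mathsf F}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Tor}{Tor}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title[Minimal resolutions over monomial rings]{Minimal resolutions over monomial rings via algebraic discrete Morse theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S=k[x_1,\ldots,x_n]$. J\"ollenbeck and Welker built a commutative Anick resolution of $k$ over $S/\aaf$ and proved it minimal when $\ini(\aaf)$ is quadratic or a complete intersection. We give a construction that is minimal for every monomial ideal and applies to modules other than $k$.
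\begin{itemize}
\item[(i)] We construct the minimal free resolution of every finitely generated multigraded module over every monomial ring. A basis is given by words in a finite alphabet, and the differential by an explicit acyclic matching. It follows that the Betti numbers of such a module are eventually non-decreasing.
\item[(ii)] For arbitrary $\aaf$ the same matching resolves every finitely generated $S/\aaf$-module, with the least ranks that can depend only on initial terms. The resolution of $k$ is minimal once its ranks are the Betti numbers in degrees $\le 2n$. This bound is optimal up to an additive constant.
\item[(iii)] We resolve $S/\aaf$ as a bimodule, again minimally for all monomial ideals.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Anick's resolution \cite{An} of the residue class field $k$ over a non-commutative algebra is built from a Gr\"obner basis and is minimal whenever the relations are monomials. Using the algebraic form of Forman's discrete Morse theory, due to them and to Sk\"oldberg \cite{Sk}, J\"ollenbeck and Welker \cite[Theorem 3.6]{JW} obtained an analogue over $A=S/\aaf$, where $S=k[x_1,\ldots,x_n]$. They proved minimality for quadratic Gr\"obner bases and for initial ideals that are complete intersections. Their resolution is not minimal for all monomial ideals, because its basis does not depend on the characteristic of $k$, while the Betti numbers do. In this paper we construct a commutative Anick resolution that is minimal for all monomial ideals.

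Over a monomial ring the ranks in the minimal resolution of $k$ are well understood. Backelin \cite{Ba} proved that the Poincar\'e-Betti series is rational, Lescot \cite{Le} extended this to multigraded modules, and Berglund \cite{Be} computed the denominator. J\"ollenbeck \cite{Jo} conjectured a basis of partially commuting words in connected sets of generators, and proposed to reach it by a Morse matching. To our knowledge the resolution itself has been constructed only for special classes. These include complete intersections, Golod rings, Koszul rings, rings with minimal Taylor resolution \cite{CR}, and rings in two variables \cite{Wh}. Over Golod rings Burke \cite{Bu} resolves all modules from finite data. Over $S$ itself, minimal resolutions of monomial ideals are constructed in \cite{EMO,Tc} from splittings of finitely many complexes of vector spaces.

Section \ref{tools} recalls our two tools, Morse matchings and the relative bar resolution of Iyengar \cite{Iy} and Burke \cite{Bu}.

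Section \ref{mon} contains the main result, Theorem \ref{main}. It gives the minimal free resolution of any finitely generated multigraded module over any monomial ring. The alphabet is taken from the complexes in \cite{Be}, and for the module $k$ the basis has the shape foreseen in \cite{Jo}. As in \cite{JW}, the differential is a sum over reduction paths, and we do not claim that it is free of cancellation. The proof does not use the formulas of Backelin, Lescot or Berglund, and recovers them. We then determine the growth of the Betti numbers. This answers Avramov's question \cite[Problem 4.3.3]{Av}, whether they are eventually non-decreasing, for multigraded modules over monomial rings.

In Section \ref{gen} we pass to arbitrary ideals and modules. That resolutions deform along a Gr\"obner degeneration is a known principle \cite{An,DK}. Here the deformed resolution is given by the same matching and finitely many operations. We show that its minimality for $k$ is decided in homological degrees $\le 2n$, and in general not in degrees $\le 2n-6$. We have not determined the exact threshold between these values.

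Section \ref{hoch} treats $A$ as an $A\otimes A$-module. Appendix \ref{app} supplies the proofs concerning the bar resolution.

\section{Morse matchings and the bar resolution}\label{tools}

Throughout, $k$ is a field, $\mm=(x_1,\ldots,x_n)$, and $\prec$ is a monomial order on $S$. Modules are finitely generated. We write $|z|$ for homological degree and put $\beta^A_i(M)=\dim_k\Tor^A_i(M,k)$. A complex is minimal if its differential vanishes modulo $\mm$.

Consider a complex of free modules over a commutative ring with a finite basis in each degree. Its graph has an edge $c\to c'$ of weight $[c:c']$ whenever the coefficient $[c:c']$ of $c'$ in the boundary of $c$ is non-zero. Let $\Mc$ be a set of pairwise disjoint edges whose weights are units. Reverse each edge of $\Mc$ and give it the weight $-1/[c:c']$. If the new graph has no directed cycle, $\Mc$ is an \emph{acyclic matching}. Unmatched basis elements are \emph{critical}. Let $\Gamma(c,c')$ be the sum, over all paths from $c$ to $c'$ in the new graph, of the product of the weights.

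\begin{Thm}[{\cite[Theorem 2.2]{JW}, \cite{Sk}}]\label{morse}
The critical elements are the basis of a complex, the Morse complex, with differential
\begin{equation}\label{diff}
\partial c=\sum_{c'\text{ critical},\ |c'|=|c|-1}\Gamma(c,c')\,c'.
\end{equation}
The maps $\pi(c)=\sum_{c'\text{ critical}}\Gamma(c,c')c'$ to the Morse complex and $\iota(c)=\sum_{c'}\Gamma(c,c')c'$ from it, both summed over $|c'|=|c|$, are homotopy equivalences.
\end{Thm}

Let $A=S/\aaf$ and let $M$ be an $A$-module. Let $T$ and $U$ be finite $S$-free resolutions of $A$ and $M$, with $T_0=S$. Let $Y$ be the suspension of $T_{\ge1}$, so that $t\in T_{\geq 1}$ gives $[t]\in Y$ of degree $|t|+1$. Put
\[
\Yc=\bigoplus_{q\ge0}Y^{\otimes q},\qquad W=\Yc\otimes_S U,
\]
and write elements of $W$ as $[t_1|\ldots|t_q]u$. Define $\kappa:Y\to S$ by $\kappa[t]=dt$ if $|t|=1$ and $\kappa[t]=0$ if $|t|>1$.

Consider $S$-linear maps $\mu:\Yc\to Y$ and $\nu:W\to U$ of degree $-1$ with $\mu[\,]=0$, $\mu[t]=-[dt]$ for $|t|>1$, and $\nu(u)=du$. With the Koszul sign rule set
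\[
b=\sum 1^{\otimes i}\otimes\mu\otimes 1^{\otimes j},\qquad D=b\otimes 1+\sum 1^{\otimes i}\otimes\nu .
\]
We call $(\mu,\nu)$ a \emph{system of operations} if
\begin{equation}\label{ainf}
\mu b=\kappa\otimes1-1\otimes\kappa,\qquad \nu D=\kappa\otimes 1,
\end{equation}
where the right hand sides are zero outside $Y\otimes Y$ and $Y\otimes U$, respectively. These are the $A_\infty$-structures of \cite{Bu}. Since $T$ and $U$ are bounded, $\mu$ and $\nu$ are non-zero on only finitely many basis elements.

\begin{Thm}[{\cite{Iy}, \cite[Theorem 3.13]{Bu}}]\label{bar}
For a system of operations, $(A\otimes_SW,D)$ is an $A$-free resolution of $M$.
\end{Thm}

A proof in the cases that we use is included in Appendix \ref{app}.

\section{Resolution of modules in the monomial case}\label{mon}

Let $I\subset\mm^2$ be a monomial ideal with ordered set $G$ of minimal generators, and let $A=S/I$. Let $M$ be a multigraded $A$-module, shifted so that its degrees lie in $\mathbb N^n$. We write the multidegree of a homogeneous element $z$ as a monomial $m(z)$. Two elements are \emph{coprime} if their multidegrees are.

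For $T$ we take the Taylor resolution. In the exterior algebra over $S[x_1^{-1},\ldots,x_n^{-1}]$ on symbols $\varepsilon_f$, $f\in G$, with $d\varepsilon_f=1$, it is the $S$-span of the elements
\[
\tau_F=\lcm(F)\bigwedge_{f\in F}\varepsilon_f,\qquad F\subset G.
\]
It is a differential graded algebra. We put $\mu[t|t']=(-1)^{|t|}[tt']$, and $\mu=0$ on longer words. Let $U$ be a finite multigraded $S$-free resolution of $M$, for example the minimal one. Choose a homogeneous $\nu$ satisfying \eqref{ainf}; see Appendix \ref{app}. If $U$ is a differential graded $T$-module, one may take $\nu([t]u)=tu$, and $\nu=0$ on longer words.

Let $X=W/\mm W$, with differential $\bar D$. We may divide the basis of $U$ into classes, provided that modulo $\mm$ the map $\nu$ sends $\Yc\otimes u$ into the span of the class of $u$. A single class is always allowed. For each class fix a monomial $\omega$ divisible by the multidegrees of its members. The complex $X$ is a direct sum over the classes. We work in each summand separately and suppress the class from the notation.

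\subsection{Letters and cells}

Join two elements of $G$ by an edge if they are not coprime. For a monomial $m$ let $C_m$ be the vector space spanned by the $\tau_F$ with $F$ non-empty and connected and $\lcm(F)=m$. Its differential $d_C$ keeps those terms of $d\tau_F$ that belong to this basis. These are Berglund's complexes \cite{Be}. With $\bar T=T/\mm T$ and $\bar T_+=\bar T_{\ge1}$ we have $\bigoplus_mC_m=\bar T_+/\bar T_+^2$.

A finite-dimensional complex of vector spaces has an \emph{adapted basis}. It consists of cycles representing a basis of the homology, and of pairs $z^+,z^-$ with $dz^+=z^-$. Fix an adapted basis of every $C_m$ and call its elements, viewed in $T$, \emph{letters}. The letters representing homology are \emph{essential}. For every $\gamma\mid\omega$ fix also an adapted basis of the finite-dimensional complex $X_\gamma$. Its elements representing homology are the \emph{roots}. Thus the roots form a basis of $\Tor^A(M,k)$ in the multidegrees dividing $\omega$. There are finitely many letters and roots.

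A \emph{block} is a non-empty set of pairwise coprime letters. We identify it with their product in order of increasing multidegree. Every $\tau_F$ is, up to sign, the product of the elements belonging to the components of $F$. Hence the blocks form a basis of $T_{\ge1}$, and $W$ has a basis of \emph{cells}
\[
c=[B_1|\ldots|B_q]u,\qquad B_i\text{ blocks},\ u\text{ a basis element of }U.
\]
In $\bar T$ the product of two blocks is $\pm$ their union if they are coprime, and zero otherwise. For a letter $a$ we have $da\in d_Ca+\bar T_+^2$. So every term of $\bar Dc$ arises from one of four moves:
\begin{itemize}
\item[(a)] merge two adjacent coprime blocks;
\item[(b)] replace a letter $a^+$ by $a^-$;
\item[(c)] replace a letter, inside its block, by two or more pairwise coprime letters with the same total multidegree;
\item[(d)] apply $\nu$ modulo $\mm$ to $u$ and some final blocks, possibly none.
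\end{itemize}

The occurrences of letters in $c$ are its \emph{pieces}. We order them by the transitive closure of this rule: if two pieces are not coprime, the left one lies above the right one. The result is a heap in the sense of Viennot \cite{Vi}.

Call a down-set $Q$ of pieces \emph{small} if $m(u)\prod_{p\in Q}m(p)$ divides $\omega$. The empty set is small. The pieces involving a given variable form a chain, so the union of two small down-sets is small.

\begin{Def}
The \emph{core} of $c$ is its largest small down-set $Q$, and $\gamma(c)=m(u)\prod_{p\in Q}m(p)$. The other pieces are \emph{outer}, and $N(c)$ is their number. They are listed as $p_1,\ldots,p_N$, where $p_i$ has the least multidegree among the maximal outer pieces that remain after removing $p_1,\ldots,p_{i-1}$. Finally, $j(c)$ is the largest $j\le N$ such that $B_i=\{p_i\}$ and $p_i$ is essential for all $i\le j$.
\end{Def}

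The list is well defined, since incomparable pieces are coprime and so have different multidegrees. A small down-set is the core if and only if adding any minimal piece of its complement destroys smallness.

\begin{Lem}\label{mono}
Along an edge of the graph of $X$ one of the following holds.
\begin{enumerate}
\item $\gamma$ is replaced by a proper multiple.
\item $\gamma$ is unchanged and $N$ increases.
\item $\gamma$, $N$ and the poset of outer pieces with their multidegrees are unchanged, and $j$ does not increase.
\end{enumerate}
\end{Lem}

\begin{proof}
Moves (a) and (b) preserve the poset of all pieces with their multidegrees.

In move (d) the new basis element of $U$ has the multidegree of $u$ times that of the absorbed pieces, and this monomial divides $\omega$. So the absorbed pieces belong to the core. The small down-sets of the new cell correspond to the old ones that contain the absorbed pieces. Hence $\gamma$ and the outer poset are preserved.

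In move (c) every relation between new pieces comes from a relation between old ones. So the pieces coming from the old core form a small down-set, and the old $\gamma$ divides the new one. If the two are equal, this down-set is the new core. Then $N$ increases if the replaced piece was outer, and the outer poset is unchanged otherwise.

It remains to see that $j$ does not increase when the outer poset is unchanged and $j<N$. No move separates pieces of one block or turns an inessential outer piece into an essential one. Move (c) on a core piece leaves core pieces in its block. Move (d) cannot absorb $B_{j+1}$, since $p_{j+1}$ lies in this block or to its right. A merge involving one of $B_1,\ldots,B_j$ lowers $j$, and a merge of $B_{j+1}$ with $B_{j+2}$ does not produce a singleton.
\end{proof}

\subsection{The matching}

Let $c=[B_1|\ldots|B_q]u$ and $j=j(c)$. If $j<N$, put $p=p_{j+1}$. There are three types of cells.

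\medskip
\noindent{\sf Type I:} $j<N$ and $B_{j+1}\ne\{p\}$. We match
\[
[\ldots|B|\{p\}|\ldots]u\ \longrightarrow\ [\ldots|B\cup\{p\}|\ldots]u,
\]
where $B$ is in a position $>j$. Thus, if $p$ is not alone in its block, it is split off to the right. If it is alone, it is merged with its left neighbour. The merge is possible because $p$ is maximal among the pieces of $B_{j+1},\ldots,B_q$, so that it is coprime to all such pieces on its left.

\medskip
\noindent{\sf Type II:} $j<N$ and $B_{j+1}=\{p\}$. Then $p$ is a letter $a^+$ or $a^-$. We match the two cells that differ by the exchange $a^+\to a^-$ at this place.

\medskip
\noindent{\sf Type III:} $j=N$. Then $c=[v_1|\ldots|v_N]z$, where the $v_i$ are essential letters and $z$ is a cell of multidegree $\gamma\mid\omega$. By the definitions, such an expression has core $z$ and outer pieces $p_i=v_i$ exactly when the word $v_1\cdots v_N$ has the following two properties.

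\begin{Def}
A word $v_1\cdots v_N$ in essential letters is \emph{normal} if there are no $i<h$ such that $m(v_h)\prec m(v_i)$ and $v_h$ is coprime to all of $v_i,\ldots,v_{h-1}$. It is \emph{attached to $\gamma$} if $\gamma\, m(v_i)\nmid\omega$ for every $v_i$ that is coprime to all letters on its right.
\end{Def}

These properties do not involve $z$. So the cells of Type III with a given word and a given $\gamma$ span $[v_1|\ldots|v_N]X_\gamma$. In this space we change to the adapted basis of $X_\gamma$, and we match
\[
[v_1|\ldots|v_N]z^+\ \longrightarrow\ [v_1|\ldots|v_N]z^- .
\]
From now on the cells of Type III are these new basis elements. They are combinations of old cells with the same $\gamma$, $N$ and $j$, so Lemma \ref{mono} remains true.

\medskip
Let $\Mc$ be the set of all these pairs. Partners have the same type, the same multidegree, and the same $\gamma$, $N$ and $j$. The rule applied to either partner returns the other. In each pair a single term of $D$ contributes to the weight, which is therefore $\pm1$.

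\begin{Lem}\label{acyc}
$\Mc$ is an acyclic matching on $A\otimes_SW$.
\end{Lem}

\begin{proof}
An edge that is not an edge of $X$ leads to a cell whose multidegree is a proper divisor. So a cycle would lie in the graph of $X$. By Lemma \ref{mono}, the values $\gamma$, $N$ and $j$ are constant on it. No two reversed edges are consecutive, and the homological degree returns to its initial value. Hence reversed and unreversed edges alternate. Every unreversed edge of the cycle thus leads from the upper cell of one pair to the lower cell of another.

Suppose the cycle contains an upper cell of Type I. A move that keeps $\gamma,N,j$ and leaves $p$ alone in its block gives another upper cell of Type I. Merging $p$ to the left is the matched edge. So the next edge merges $p$ with its right neighbour, and the whole cycle is of Type I. This merge preserves the number of pieces in the blocks strictly to the left of $p$, whereas every reversed edge increases it. This is impossible.

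From an upper cell of Type II, an unmatched move that keeps $\gamma,N,j$ gives either a cell of Type I or another upper cell of Type II. So the cycle contains no cell of Type II.

For Type III the only moves that keep $\gamma,N,j$ are those given by the differential of $X_\gamma$. In the adapted basis these are the matched edges.
\end{proof}

\begin{Lem}\label{noedge}
No edge of the graph of $X$ ends in a critical cell.
\end{Lem}

\begin{proof}
Let $c=[v_1|\ldots|v_N]r$ be critical, so that $r$ is a root, say of multidegree $\gamma$. Let $v_i^*$ be the coordinate function of $v_i$ in the basis of blocks. Let $r^*$ be that of $r$ in the adapted basis of $X_\gamma$, extended by zero to $X$. All cells that involve $[v_1|\ldots|v_N]X_\gamma$ are of Type III. So the coordinate function of $c$ is, up to sign,
\[
c^*=v_1^*\otimes\cdots\otimes v_N^*\otimes r^* .
\]
We must show that $c^*\bar D=0$. We have $r^*\bar D=0$ because the basis is adapted. By induction it suffices to prove that $\xi\bar D=0$ implies $(v^*\otimes\xi)\bar D=0$ for an essential letter $v$.

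Apart from a term in $U/\mm U$, the element $\bar D([B]w)$ is a signed sum of $[dB]w$, of the merge of $B$ with the first block of $w$, and of $[B]\bar Dw$. The function $v^*$ vanishes on $\bar T_+^2$ and on the image of $d_C$, hence on $d\bar T_+$. This disposes of the first two terms, and $\xi$ kills the third. Finally, $v^*\otimes\xi$ vanishes on $U/\mm U$.
\end{proof}

\subsection{An Anick resolution for monomial rings}

\begin{Thm}\label{main}
Let $A$ be a monomial ring and $M$ a multigraded $A$-module. The Morse complex $\FF$ of $\Mc$ is the minimal multigraded $A$-free resolution of $M$. Its basis consists of the elements
\[
[v_1|\ldots|v_N]\,r,\qquad N\ge0,
\]
where $r$ is a root and $v_1\cdots v_N$ is a normal word attached to $m(r)$. Such an element has homological degree $|r|+\sum(|v_i|+1)$. The differential is given by \eqref{diff}.
\end{Thm}

\begin{proof}
The listed elements are the critical cells. By Theorems \ref{morse} and \ref{bar} and Lemma \ref{acyc}, $\FF$ is a resolution of $M$. The last edge of a path in \eqref{diff} is unreversed and ends in a critical cell. By Lemma \ref{noedge} its weight lies in $\mm$.
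\end{proof}

All linear algebra takes place in the finitely many complexes $C_m$ and $X_\gamma$ and in the choice of $\nu$. The infinite resolution is then produced by the three matching rules.

For the residue class field no roots need to be computed. Let $U=K$ be the Koszul complex, with basis $e_J$, $J\subset\{1,\ldots,n\}$. For $f\in G$ let $i(f)$ be the least index of a variable dividing $f$. Sending $\varepsilon_f$ to $e_{i(f)}/x_{i(f)}$ defines a map of differential graded algebras
\[
\varphi:T\to K,\qquad \varphi(\tau_F)=\lcm(F)\bigwedge_{f\in F}\frac{e_{i(f)}}{x_{i(f)}} .
\]
Indeed, the product vanishes unless the $i(f)$ are distinct, and in that case the denominator divides $\lcm(F)$. For $F\neq\emptyset$ the two cannot be equal, since otherwise the $f\in F$ with largest $i(f)$ would be a variable. So $\nu([t]u)=\varphi(t)u$ vanishes modulo $\mm$. We may therefore let each $e_J$ form its own class, with $\omega=m(e_J)$. Then $e_J$ is the only root of its class, all cores are empty, and all words are attached.

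\begin{Cor}\label{field}
Over any monomial ring, the minimal free resolution of $k$ has the basis $[v_1|\ldots|v_N]e_J$, where $J\subset\{1,\ldots,n\}$ and $v_1\cdots v_N$ is a normal word. Its differential is \eqref{diff}, with weights given by the Taylor algebra and by $\varphi$.\qed
\end{Cor}

\begin{Ex}
Let $G$ consist of $f=x_1^2$, $g=x_1x_2$, $h=x_2^2$, with $f\prec g\prec h$. The letters are $\tau_f,\tau_g,\tau_h,\tau_{fg},\tau_{gh},\tau_{fgh}$, and all are essential. A word is normal if it has no factor $\tau_h\tau_f$. We have
\begin{align*}
D[\tau_{fgh}]&=-x_1[\tau_{gh}]-x_2[\tau_{fg}]+[\tau_f\tau_h],\\
D[\tau_h|\tau_f]&=[\tau_f\tau_h]+x_1[\tau_h]e_1 .
\end{align*}
The cells $[\tau_h|\tau_f]$ and $[\tau_f\tau_h]$ are matched. Hence
\[
\partial[\tau_{fgh}]=-x_1[\tau_{gh}]-x_2[\tau_{fg}]-x_1[\tau_h]e_1 .
\]
\end{Ex}

\begin{Rem}
The choice of letters cannot be made independent of $k$. For the Stanley--Reisner ideal of the six-vertex projective plane no two generators are coprime, so $H(C_m)=\Tor^S(A,k)_m$ for $m\ne1$. Characteristic $2$ then produces two additional essential letters, and the Betti numbers of $k$ change.
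\end{Rem}

\subsection{The Poincar\'e-Betti series}

Let $E$ be the set of essential letters, and put $\|v\|=|v|+1$. For $L\subset E$ define
\[
\chi_L=\sum_Z\ \prod_{v\in Z}\big(-m(v)\,t^{\|v\|}\big),
\]
where $Z$ runs over the sets of pairwise coprime letters in $L$. Normal words are the lexicographic normal forms of heaps \cite{AK}. By the inversion formula of Cartier, Foata and Viennot \cite{CF,Vi}, for $L'\subset L$ the quotient $\chi_{L'}/\chi_L$ is the generating function of the heaps on $L$ with no minimal piece in $L'$. For a root $r$ let $E(r)=\{v\in E: m(r)m(v)\mid\omega\}$. Theorem \ref{main} gives:

\begin{Cor}\label{series}
The multigraded Poincar\'e-Betti series of $M$ is
\[
P^A_M=\sum_{r\text{ a root}}m(r)\,t^{|r|}\,\frac{\chi_{E(r)}}{\chi_E}.
\]
In particular $P^A_k=\prod_i(1+x_it)/\chi_E$.\qed
\end{Cor}

The last formula is Berglund's \cite{Be}, and the rationality of $P^A_M$ is Lescot's theorem \cite{Le}. The multigrading is needed here: Roos \cite{Ro} found a monomial ring whose graded modules have no common denominator.

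What we use next is that every summand has non-negative coefficients. For the rest of this section set $x_1=\cdots=x_n=1$ in all series. Two letters are adjacent if they are not coprime. The following lemma is a weighted form of a result of Goldwurm and Santini \cite{GS}.

\begin{Lem}\label{root}
Let $L\subset E$ be non-empty and connected. Then $\chi_L$ has a simple zero $\rho_L>0$ and no zero of smaller modulus. For $L'\subsetneq L$, the polynomial $\chi_{L'}$ has no zero with $|t|\le\rho_L$. If the numbers $\|v\|$, $v\in L$, have greatest common divisor $1$, then $\rho_L$ is the only zero of $\chi_L$ of its modulus.
\end{Lem}

\begin{proof}
We use induction on $|L|$, the case $|L|=1$ being clear. Fix $v\in L$. Let $L_1=L\setminus\{v\}$, and let $L_2$ be the set of letters of $L$ coprime to $v$. Then
\[
\chi_L=\chi_{L_1}(1-g),\qquad g=t^{\|v\|}\chi_{L_2}/\chi_{L_1},
\]
and $g$ has non-negative coefficients.

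Let $\rho'$ be the least of the numbers $\rho$ for the components of $L_1$. The polynomials $\chi$ are multiplicative over these components, and each component contains a neighbour of $v$. By induction, $g$ converges for $|t|<\rho'$ and tends to infinity as $t$ increases to $\rho'$. Also, no $\chi_{L'}$ with $L'\subset L_1$ vanishes for $|t|<\rho'$. So $g(\rho_L)=1$ for a unique $\rho_L\in(0,\rho')$. This is a simple zero of $\chi_L$ of least modulus. As $v$ was arbitrary, the assertion on proper subsets follows.

List $L$ as $v,v_1,v_2,\ldots$ so that each letter is adjacent to an earlier one. For each $i\ge0$ the heap of the word $v_i\cdots v_1$ is counted by $\chi_{L_2}/\chi_{L_1}$. So the exponents occurring in $g$ have the same greatest common divisor as the $\|v\|$, $v\in L$. If it is $1$, the triangle inequality shows that $g(t)=1$ and $|t|=\rho_L$ force $t=\rho_L$.
\end{proof}

Call $f\in G$ \emph{isolated} if it is coprime to all other generators. Let $I'$ be the ideal generated by the remaining elements of $G$.

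\begin{Thm}\label{growth}
For a multigraded $A$-module $M$ one of the following holds.
\begin{enumerate}
\item $M$ has finite projective dimension over $S/I'$.
\item $\beta_i^A(M)\sim C\,i^e\lambda^i$ for some $C>0$, $\lambda>1$ and integer $e\ge0$.
\end{enumerate}
In both cases the sequence $\beta^A_i(M)$ is eventually non-decreasing.
\end{Thm}

\begin{proof}
Each $\tau_f$ is an essential letter, so the components of $E$ correspond to those of $G$. An isolated generator gives the factor $1-t^2$ of $\chi_E$. Let $L$ be any other component. It contains two adjacent letters $\tau_f,\tau_g$. All words in these two letters are normal, so $\rho_L<1$.

Choose such a pair with $m=\lcm(f,g)$ minimal under divisibility. Any other generator $h\mid m$ is adjacent to $f$, since otherwise $h\mid g$. Likewise $h$ is adjacent to $g$. By minimality $\lcm(f,h)=\lcm(g,h)=m$. Repeating the argument with these pairs shows that any two generators dividing $m$ are adjacent and have least common multiple $m$. So $C_m$ is spanned by all subsets of size $\ge2$ of these generators, and $H_2(C_m)\ne0$. Thus $L$ contains letters with $\|v\|=2$ and with $\|v\|=3$, and all of Lemma \ref{root} applies.

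The summand of a root $r$ in Corollary \ref{series} is $t^{|r|}$ times the product of the factors $\chi_{L\cap E(r)}/\chi_L$ over all components $L$. Suppose that some factor of some root is different from $1$, with $L$ not coming from an isolated generator. Let $\rho$ be the least $\rho_L$ for which this happens. By Lemma \ref{root}, no summand has a pole in $|t|\le\rho$ other than $\rho$, and some summand tends to $+\infty$ as $t$ increases to $\rho$. All summands are positive on $(0,\rho)$. So $\rho$ is the only pole of $P^A_M$ in this disc, which gives (2) with $\lambda=1/\rho$. Then $\beta_{i+1}^A(M)/\beta_i^A(M)$ tends to $\lambda>1$.

Otherwise the denominator of $P^A_M$ divides a power of $1-t^2$, and the Betti numbers are bounded by a polynomial. The ring $A$ is the quotient of $A'=S/I'$ by the regular sequence of isolated generators, say of length $c$. By \cite[Proposition 3.3.2]{Av}, $P^{A'}_M\le(1+t)^cP^A_M$ coefficientwise. So (2) fails over $A'$. As $I'$ has no isolated generators, the preceding paragraph shows that $P^{A'}_M$ is a polynomial. This is (1). In particular $M_\mm$ has finite complete intersection dimension, and such modules have eventually non-decreasing Betti numbers by \cite[Section 7]{AGP}.
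\end{proof}

\section{Resolution of modules in the general case}\label{gen}

Now let $A=S/\aaf$ be arbitrary, and put $I=\ini(\aaf)$ and $A_0=S/I$. After eliminating the variables that are leading monomials, we may assume $I\subset\mm^2$. Let $M=S^s/\Omega$ be an $A$-module. Extend $\prec$ to a monomial order on $S^s$. Then
\[
M_0=S^s/\ini(\Omega)=\bigoplus_{l=1}^s S/J_l
\]
with monomial ideals $J_l\supset I$. Apply Section \ref{mon} to each $S/J_l$ over $A_0$, with a resolution beginning in $S$, and take direct sums. We obtain $T,U,\mu,\nu$ and the matching $\Mc$. The modules $U$ and $W$ are now graded by the monomials of $S^s$.

A \emph{deformation} of a homogeneous map is a map that differs from it, on each basis element, by terms of strictly smaller multidegree with respect to $\prec$.

\begin{Lem}\label{deform}
There are deformations $d'$ of the differentials that make $T$ and $U$ resolutions of $A$ and $M$. For these there is a system of operations $(\mu',\nu')$ deforming $(\mu,\nu)$.
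\end{Lem}

The proof, in Appendix \ref{app}, takes finitely many applications of the division algorithm. We write $\kappa'$, $b'$ and $D'$ for the associated maps.

\begin{Thm}\label{general}
$\Mc$ is an acyclic matching on $(A\otimes_SW,D')$. Its Morse complex is an $A$-free resolution of $M$, with the basis of Theorem \ref{main} for $M_0$ and the differential \eqref{diff}. Its rank in degree $i$ is $\beta_i^{A_0}(M_0)$.
\end{Thm}

\begin{proof}
The edges between cells of equal multidegree, with their weights, are the same as in the monomial case. All other edges lower the multidegree. So Lemma \ref{acyc} carries over, and Theorems \ref{morse}, \ref{bar} and \ref{main} give the rest.
\end{proof}

No construction whose ranks depend only on $k$, $\ini(\aaf)$ and $\ini(\Omega)$ can be smaller, since it must also apply to $A_0$ and $M_0$. In particular, for $M=k$ our ranks never exceed those of \cite[Theorem 3.6]{JW}, so our resolution is minimal whenever that one is.

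\subsection{A finite criterion for minimality}

Assume $\aaf\subset\mm$ and $M=k$. We use the data of Corollary \ref{field}, leaving the differential of $K$ undeformed.

\begin{Lem}\label{bound}
An essential letter $v$ whose multidegree involves $s$ variables has $\|v\|\le2s$.
\end{Lem}

\begin{proof}
We show by induction on $s$ that $H_i(C_m)=0$ for $i>2s-1$. Filter $(\bar T_+^2)_m$ by the number of letters in a block. The quotients are sums of complexes $C_{m_1}\otimes\cdots\otimes C_{m_c}$, where $m=m_1\cdots m_c$ is a factorization into $c\ge2$ pairwise coprime monomials. By induction their homology vanishes above degree $2s-2$. Also $H_i(\bar T_m)=\Tor^S_i(A_0,k)_m$ vanishes for $i>s$, as the Koszul complex shows. Now use the exact sequence
\[
H_i(\bar T_m)\to H_i(C_m)\to H_{i-1}((\bar T_+^2)_m).\qedhere
\]
\end{proof}

\begin{Thm}\label{crit}
The following are equivalent.
\begin{enumerate}
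\item The resolution of $k$ in Theorem \ref{general} is minimal.
\item $\beta_i^A(k)=\beta_i^{A_0}(k)$ for all $i$.
\item $\beta_i^A(k)=\beta_i^{A_0}(k)$ for $i\le2n$.
\end{enumerate}
\end{Thm}

\begin{proof}
Only (3)$\Rightarrow$(1) needs proof. Let $X'=(W/\mm W,D')$ and $C'=(\Yc/\mm\Yc,b')$. The latter is a complex because $\kappa'$ vanishes modulo $\mm$. The part of $\Mc$ in the class of $e_\emptyset$ is an acyclic matching on $C'$, and its critical cells are the normal words. Let $c_i$ be the number of those of degree $i$. Filtering $X'$ by the degree in $K$ gives
\[
\beta_i^A(k)\le\sum_h\binom nh\dim H_{i-h}(C')\le\sum_h\binom nh c_{i-h}=\beta_i^{A_0}(k).
\]
So (3) gives $\dim H_i(C')=c_i$ for $i\le2n$. Hence the Morse differentials of both $C'$ and $X'$ into degrees $\le2n$ vanish.

A \emph{lift} of a critical cell $c$ is a cocycle of degree $|c|$ that vanishes on cells of multidegree $\prec m(c)$ and agrees with $c^*$ on cells of multidegree $m(c)$. If $|c|\le2n$, then $c^*\pi$ is a lift. Indeed, it is a cocycle, paths never raise the multidegree, and by Lemma \ref{noedge} no non-trivial path of constant multidegree ends in $c$. By Lemma \ref{bound}, every essential letter thus has a lift on $C'$. Every $e_J$ has a lift on $X'$.

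Deconcatenation is a chain map $X'\to C'\otimes X'$. So the tensor product of lifts of $[v_1],\ldots,[v_N]$ and $e_J$ defines a cocycle $\zeta_c$ on $X'$. Since $\prec$ is multiplicative, $\zeta_c$ is, up to sign, a lift of $c=[v_1|\ldots|v_N]e_J$. By Lemma \ref{noedge} again, the matrix $(\zeta_c(\iota c'))$, indexed by the critical cells of a fixed degree, is triangular with diagonal entries $\pm1$. So the dual of the Morse complex of $X'$ has a basis of cocycles, and its differential is zero.
\end{proof}

That some bound depending on $I$ exists can also be deduced from the finite generation of $\operatorname{Ext}_{A_0}(k,k)$, due to Backelin and Roos \cite{BR}. A criterion of the same kind for the Golod property is in \cite{Bu}. The next example shows that our bound is nearly exact.

\begin{Ex}
For every $n\ge6$ there is a homogeneous ideal $\aaf$ such that $\beta_i^A(k)=\beta_i^{A_0}(k)$ for $i\le2n-6$, but not for $i=2n-5$.

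Put $q=n-2$ and $R=k[x_1,\ldots,x_q]/(x_1^3,\ldots,x_q^3)$. Let $\Delta$ be the cycle with edges $\{1,2\},\ldots,\{q,1\}$, and set
\[
M_1=R/(x_ix_j:\ i<j,\ \{i,j\}\notin\Delta),\qquad M_2=R/(x_i^2x_j^2:\ i<j).
\]
Since $\Delta$ has no triangles, there is an $R$-linear map from the ideal of $M_2$ to $M_1$ that sends $x_1^2x_2^2$ to itself and the other generators to zero. It defines an extension $0\to M_1\to M\to M_2\to0$. Here $M$ has generators $y_1,y_2$ of degree zero. Its relations are those of $M_1y_1\oplus M_2y_2$, except that $x_1^2x_2^2y_2=x_1^2x_2^2y_1$.

Let $A=R\ltimes M$, a quotient of $k[x_1,\ldots,x_q,y_1,y_2]$, and take an order with $y_2\succ y_1$. Comparing dimensions gives $A_0=R\ltimes(M_1\oplus M_2)$. By \cite{Gu}, $P_k^{R\ltimes M}=P^R_k/(1-tP^R_M)$, and likewise for $A_0$. So it suffices to show that the least $i$ for which the connecting map $\delta:\Tor_{i+1}^R(M_2,k)\to\Tor_i^R(M_1,k)$ is non-zero is $i=2q-2$.

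Resolve $k$ by the tensor product of the periodic complexes with maps $x_j,x_j^2,x_j,\ldots$, and consider a degree $\alpha\in\mathbb N^q$ with support $\sigma$. After tensoring with one of our modules, this degree is the total complex of a cube with one direction for each $j\in\sigma$. In direction $j$ the exponent of $x_j$ is raised from $0$ to $1$, from $1$ to $2$, or from $0$ to $2$, according as $\alpha_j\equiv1,2,0\pmod 3$. The first map is bijective for $M_2$, and the second is bijective for $M_1$. So $\delta$ vanishes unless $3$ divides all $\alpha_j$.

In that case the complexes for $M_1$ and $M_2$ are the augmented cochain complexes of $\Delta|_\sigma$ and of the discrete set $\sigma$. A face with $h$ vertices has homological degree $2|\alpha|/3-h$. For $\sigma\neq\emptyset$ the map $\delta$ becomes $\tilde H^0(\sigma)\to\tilde H^1(\Delta|_\sigma)$, and for $\sigma=\emptyset$ it is zero. The target vanishes unless $\sigma=\{1,\ldots,q\}$. For this $\sigma$, the indicator function of the vertex $1$ maps to $\pm$ that of the edge $\{1,2\}$, a non-zero class. The smallest such $\alpha$ is $(3,\ldots,3)$, and it gives $i=2q-2$.
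\end{Ex}

\section{Application to the Hochschild resolution}\label{hoch}

In \cite[Theorem 5.2]{JW} the minimal resolution of $A$ over $A\otimes_kA$ is given when $\ini(\aaf)$ is a complete intersection. Theorem \ref{general} covers all ideals.

\begin{Thm}
Let $\aaf\subset\mm$ with $\ini(\aaf)\subset\mm^2$. The construction of Theorem \ref{general} gives a free resolution of $A$ over $A\otimes_kA$ of rank $\beta_i^{A_0}(k)$ in degree $i$. It is minimal if and only if $\beta_i^A(k)=\beta_i^{A_0}(k)$ for $i\le2n$. In particular it is minimal for every monomial ring.
\end{Thm}

\begin{proof}
Write $A\otimes A=k[x,y]/(\aaf(x)+\aaf(y))$. Order monomials by comparing first their $x$-parts and then their $y$-parts, using $\prec$. The initial ring is $A_0\otimes A_0$. The module $A$ is defined by $(x_1-y_1,\ldots,x_n-y_n)+\aaf(y)$, which has initial ideal $(x_1,\ldots,x_n)+I(y)$. So the initial module is $k\otimes A_0$, with Betti numbers $\beta_i^{A_0}(k)$. Theorem \ref{general} gives a resolution $P$ with these ranks.

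The augmented complex $P\to A$ splits as a complex of right $A$-modules. Hence $P\otimes_Ak$ resolves $k$ over $A$, and it is minimal exactly when $P$ is. Now apply Theorem \ref{crit}.
\end{proof}

\appendix

\section{The bar resolution and its deformation}\label{app}

Let $\kappa_L$ and $\kappa_R$ apply $\kappa$ to the first and the last entry of a word; both vanish on the empty word. For any $\mu$ and $\nu$ as in Section \ref{tools}, applications of these maps to disjoint subwords cancel in $b^2$ and $D^2$ by the sign rule. A telescoping sum then gives
\begin{equation}\label{A1}
b^2-\kappa_L+\kappa_R=\sum1^{\otimes i}\otimes(\mu b-\kappa\otimes1+1\otimes\kappa)\otimes1^{\otimes j}.
\end{equation}
If the first identity of \eqref{ainf} holds, we also get
\begin{equation}\label{A2}
D^2-\kappa_L=\sum1^{\otimes i}\otimes(\nu D-\kappa\otimes1).
\end{equation}
We have $\kappa\mu=0$, because words of degree $3$ have length one and $d^2=0$. Hence $b$ commutes with $\kappa_L$ and $\kappa_R$, and $D$ commutes with $\kappa_L$. For a system of operations $D^2=\kappa_L$, which vanishes modulo $\aaf$.

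\begin{proof}[Proof of Lemma \ref{deform}]
On basis elements of $T_1$ and $U_1$, let $d'$ take values in $\aaf$ and $\Omega$ with the leading terms prescribed by $d$. We continue by induction on the degree, using the following fact.

$(*)$ Let $z$ be a $d'$-cycle of positive degree, or an element of $\aaf\subset T_0$ or of $\Omega\subset U_0$. If all terms of $z$ have multidegree $\prec\gamma$, then $z=d'y$ for some $y$ with the same property.

Indeed, the leading form of $z$ is a $d$-boundary. Subtract $d'$ of a homogeneous preimage and repeat; this stops because $\prec$ is a well-order. For a basis element $e$ of the next degree, apply $(*)$ to $z=d'(de)$ and $\gamma=m(e)$, and put $d'e=de-y$. This defines $d'$, and $(*)$ shows exactness.

The map $\mu'$ is now determined on words of length one. Suppose it is defined and satisfies \eqref{ainf} in degrees $<i$. For the basis words $w$ of degree $i$ and length $\ge2$, put provisionally $\mu'w=\mu w$. By \eqref{A1},
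\[
z=(b'^2-\kappa'_L+\kappa'_R)w=(\mu'b'-\kappa'\otimes1+1\otimes\kappa')w\in Y_{i-2}.
\]
All terms of $z$ have multidegree $\prec m(w)$, since $\mu$ satisfies \eqref{ainf}. Further, $b'z=(b'^2-\kappa'_L+\kappa'_R)b'w=0$ by induction. If $i=4$, then $w$ has two entries from $T_1$, and $\kappa'z=0$ follows from $\kappa'\mu'=0$. So $z$ is the suspension of a cycle of $T$. By $(*)$ we have $z=\mu'y$ with $y\in Y_{i-1}$ of smaller multidegree. Setting $\mu'w=\mu w-y$ establishes \eqref{ainf} on $w$.

The construction of $\nu'$ is parallel. For a cell $w$ of degree $i$ with at least one block, put provisionally $\nu'w=\nu w$. By \eqref{A2}, $z=(D'^2-\kappa'_L)w$ lies in $U_{i-2}$. It has smaller multidegree, and $d'z=(D'^2-\kappa_L')D'w=0$. If $i=2$, then $z\in\Omega+\aaf U_0=\Omega$. By $(*)$ we have $z=d'y$ with $y$ of smaller multidegree, and we set $\nu'w=\nu w-y$.
\end{proof}

The last paragraph also constructs the homogeneous $\nu$ of Section \ref{mon}: start from the provisional value $0$ and choose $y$ homogeneous. This is the argument of \cite[Proposition 3.6]{Bu}.

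\begin{proof}[Proof of Theorem \ref{bar} in the cases used]
First let $T$ be the Taylor algebra and $A=S/I$. On $T\otimes_SW$ define a map $\delta$ of degree $-1$ by
\[
\delta(t\otimes w)=dt\otimes w+(-1)^{|t|}\,t\otimes Dw-(-1)^{|t|}\,tt_1\otimes w'.
\]
The last term is present when $w=[t_1]w'$. Expanding and using $D^2=\kappa_L$ gives $\delta^2=0$.

The submodule $1\otimes U$ is a subcomplex. As a module, the quotient is the direct sum of $1\otimes Y\otimes W$ and $T_{\ge1}\otimes W$. The component of $\delta$ from the first summand to the second is bijective, so the quotient is acyclic.

The augmentation $T\to A$ induces a surjective chain map $T\otimes W\to A\otimes W$. Filter its kernel by the degree in $W$. The quotients are sums of shifts of the acyclic complex $\ker(T\to A)$, so the kernel is acyclic. Hence $H(A\otimes W)=H(U)=M$.

In the situation of Section \ref{gen}, the products of standard monomials and cells form a $k$-basis of $A\otimes W$. In this basis the leading part of $D'$ is the differential of $A_0\otimes W$, which is exact in positive degrees. The argument for $(*)$ shows that $D'$ is exact there too. In degree zero the homology is the cokernel of $A\otimes U_1\to A\otimes U_0$, which is $M$.
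\end{proof}

\end{document}
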